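# Exact locally conformally Kähler manifolds have potentials, and Ugarte's conjecture on nilmanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact complex manifold with an exact locally conformally Kähler (LCK) metric has an LCK metric with positive potential and the same Lee form. We deduce Ugarte's conjecture without any invariance assumption: a non-toral LCK nilmanifold is a quotient of the Heisenberg group times $\mathbb R$. Moreover, its complex structure is automatically left-invariant up to diffeomorphism.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $n\ge2$. A Hermitian form $\omega$ is *LCK* if $d\omega=\theta\wedge\omega$ for a closed real 1-form $\theta$, the *Lee form*. It is *Vaisman* if $\theta$ is nonzero and parallel. It is *exact* if $\omega=d\eta-\theta\wedge\eta$ for a real 1-form $\eta$, that is, if its class in the twisted cohomology $H^2_\theta(X)$ vanishes.

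Write locally $\theta=-dt$, put $dd^c=i\partial\bar\partial$, and set
$$D\varphi=e^{-t}dd^c(e^t\varphi).$$
An LCK metric *with potential* is a positive form $D\varphi$ with $\varphi$ smooth and positive. Such a metric is exact.

**Previous results.** Ugarte [U] proved that a non-toral six-dimensional nilmanifold with an invariant complex structure and an LCK metric is a quotient of $H_5\times\mathbb R$. Here $H_{2n-1}$ is the Heisenberg group. He conjectured the analogous statement for all LCK nilmanifolds. It is known in the following cases:

- invariant complex structures (Sawai [Sa]);
- real dimension four (Bazzoni–Marrero [BM]);
- Vaisman metrics (Bazzoni [Ba]);
- metrics with potential (Gomes [Gom], who records the general case as open).

Ornea and Verbitsky [OV1] showed that an exact metric has the form $D\varphi$ when the first Dolbeault cohomology of the weight bundle vanishes. In general the twisted $\partial\bar\partial$-lemma fails (Goto [Got]), so one must allow the metric to change. For arbitrary compact LCK manifolds, Gentili and Otiman [GO] recently proved that the class of $d^c\theta$ is pseudoeffective, which does not give a potential.

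**New results.**

**Theorem A.** *If $X$ has an exact LCK metric with Lee form $\theta$, then it has an LCK metric with potential with Lee form $\theta$.*

No rationality of $[\theta]$ is assumed.

**Theorem B.** *Let $M=\Lambda\backslash G$ be a compact nilmanifold of dimension $2n\ge6$, not a torus. Let $J$ be any complex structure on $M$ admitting an LCK metric. Then:*

1. *$G\cong H_{2n-1}\times\mathbb R$.*
2. *$(M,J)$ is a holomorphic principal elliptic bundle over a complex torus, and $J$ is the pull-back of a left-invariant complex structure by a diffeomorphism.*

Theorem B is new already in dimension six.

**Corollary C.** *For $n\geq3$, $X$ has an exact LCK metric if and only if it embeds holomorphically in a linear Hopf manifold. In that case $b_1(X)$ is odd.*

**Method and credits.** Sections 3 and 4 construct decaying holomorphic sections on the incomplete Kähler cover. They use the Fourier–Laplace transform as in Taubes [Ta], peak sections, and a von Neumann dimension count. Sections 5–7 exclude the Hahn–Banach obstruction to a potential by a Monge–Ampère equation. This follows the scheme of Demailly–Păun [DP], in the form given by Chiose [Ch] and Popovici [Po]. The smoothing in Section 5 uses ideas of Demailly and of Błocki–Kołodziej [BK].

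## 2. Notation

Until Section 8, $\omega=d\eta-\theta\wedge\eta$ is an exact LCK form with metric $g$. By Stokes' theorem, $\theta$ is not exact.

Let $\pi:\tilde X\to X$ be the smallest cover on which $\pi^*\theta=-dt$ for a function $t$. Its deck group is $\Gamma\cong\mathbb Z^k$. We have $t(\gamma x)=t(x)+t(\gamma)$ for an injective homomorphism $t:\Gamma\to\mathbb R$. Put
$$\tilde\eta=e^t\eta,\qquad \tilde\omega=e^t\omega=d\tilde\eta,\qquad \tilde g=e^tg .$$
The metric $\tilde g$ is Kähler, while the lift of $g$ is complete with bounded geometry.

A form or current $\beta$ has *weight* $a$ if $\gamma^*\beta=e^{at(\gamma)}\beta$ for all $\gamma$. Objects of weight zero live on $X$. A function is *$\tilde\omega$-psh* if its sum with every local potential of $\tilde\omega$ is plurisubharmonic (psh). The letters $c,C$ denote positive constants that may change from line to line.

## 3. Weighted estimates on the cover

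Let $\square_0$ be the $\bar\partial$-Laplacian of $\tilde g$ on $(0,1)$-forms. Then $P=e^t\square_0$ is a $\Gamma$-invariant elliptic operator.

**Lemma 1.** *For each $\nu\in\mathbb R$ there is $C$ such that all smooth compactly supported $(0,1)$-forms $w$ satisfy*
$$\|e^{\nu t}w\|_{H^2(g)}\le C\big(\|e^{(\nu-1/2)t}Pw\|_{L^2(g)}+\|e^{(\nu+1/2)t}Pw\|_{L^2(g)}\big).$$

*Proof.* Choose a smooth map $y:\tilde X\to\mathbb R^k$ with $y(\gamma x)=y(x)+\gamma$. For $\xi\in\mathbb R^k$ and $z\in\mathbb C$ put $E=e^{i\xi\cdot y+zt}$. The operators $P_{\xi,z}=EPE^{-1}$ and $d_{\xi,z}=EdE^{-1}$, acting on $(0,1)$-forms, descend to $X$ and are polynomial in $(\xi,z)$. The first is Fredholm of index zero from $H^2$ to $L^2$. The second has injective symbol.

Fix $\xi$. We claim that $P_{\xi,z}$ is invertible outside a discrete set of $z$. Write $w=E^{-1}w_0$, where $w_0$ is a $(0,1)$-form on $X$.

First take $z=z_0=(n-1)/2$ and suppose $dw=0$. The form $i\bar w\wedge w\wedge\tilde\eta\wedge\tilde\omega^{n-2}$ has weight zero. Its differential is $i\bar w\wedge w\wedge\tilde\omega^{n-1}\geq0$, so Stokes' theorem on $X$ gives $w=0$. Thus $d_{\xi,z_0}$ is injective. The analytic Fredholm theorem, applied to $d_{\xi,z_0}^*d_{\xi,z}$, shows that $d_{\xi,z}$ is injective outside a discrete set.

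Next choose $z$ outside that set with $\operatorname{Re}z=(n-2)/2$, and suppose $Pw=0$. Since $\tilde g$ is Kähler, $\Delta_dw=0$. For this $z$, all terms in Green's formula for $(|dw|_{\tilde g}^2+|d^*w|_{\tilde g}^2)\,dV_{\tilde g}$ have weight zero. Integration over $X$ gives $dw=0$, hence $w=0$. So $P_{\xi,z}$ is invertible for one $z$, and the analytic Fredholm theorem proves the claim.

Now let $w$ have compact support, and put $\hat w(\xi,z)=\sum_\gamma\gamma^*(Ew)$. This is entire in $z$ and satisfies $P_{\xi,z}\hat w=\widehat{Pw}$. Parseval's identity reads
$$\int_{[0,2\pi]^k}\|\hat w(\xi,z)\|^2_{L^2(X)}\,d\xi=(2\pi)^k\|e^{(\operatorname{Re}z)t}w\|^2_{L^2(g)}.$$
Each $\xi_0$ has a neighbourhood, and a radius $r<1/2$, such that $P_{\xi,z}^{-1}$ is uniformly bounded for $\xi$ in that neighbourhood and $|z-\nu|=r$. For such $\xi$, Cauchy's formula gives
$$\|\hat w(\xi,\nu)\|^2\le C\int_{|z-\nu|=r}\|\widehat{Pw}(\xi,z)\|^2\,|dz|.$$
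Cover $[0,2\pi]^k$ by finitely many of these neighbourhoods and integrate. This proves the estimate with $L^2$ on the left. Interior elliptic estimates upgrade it to $H^2$. ∎

Let $L$ be the trivial Hermitian line bundle on $\tilde X$ with connection $d-i\tilde\eta$. It is holomorphic, with curvature form $\tilde\omega$. Using $\tilde g$, put $Q=\bar\partial_L+\bar\partial_L^*$ and $\square=Q^2$. From now on $\|\cdot\|$ is the $L^2(\tilde g)$ norm. If $\chi$ is real and Lipschitz and $\chi w$ has compact support, integration by parts gives
$$\|Q(\chi w)\|^2\le\operatorname{Re}\langle\square w,\chi^2w\rangle+C\big\||d\chi|_{\tilde g}\,w\big\|^2. \tag{1}$$
Fix $o\in\tilde X$ and put $\rho=e^{-(n+1)|t|}$.

**Lemma 2.** *There are $\tau,C>0$ and smooth compactly supported $(0,1)$-forms $e_1,\dots,e_m$ with the following property. Put*
$$\Pi w=\big((\gamma^*w,e_j)_{L^2(g)}\big)_{|t(\gamma o)|\le\tau,\ 1\le j\le m}.$$
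*Then all smooth compactly supported $(0,1)$-forms satisfy*
$$\|\rho w\|\le C\big(\|\rho\,\square w\|+\|\Pi w\|_{\ell^2}\big).$$
*The same $\tau,C,e_j$ work if $t$ is replaced everywhere by $t+s$, for any $s\in\mathbb R$.*

*Proof.* We have $e^t\square=P+e^tB_1+e^{2t}B_0$, where $B_j$ is $\Gamma$-invariant of order at most $j$.

Suppose $w$ is supported in $\{t\le-\tau_1\}$. Take $\nu=n+1+(n-1)/2$, so that $\|\rho w\|=\|e^{\nu t}w\|_{L^2(g)}$. Lemma 1 gives
$$\|e^{\nu t}w\|_{H^2(g)}\le C\|\rho\,\square w\|+Ce^{-\tau_1/2}\|e^{\nu t}w\|_{H^1(g)}.$$
For large $\tau_1$ it follows that $\|\rho w\|\le C\|\rho\,\square w\|$.

Suppose $w$ is supported in $\{t\ge\tau_1\}$. The Ricci form of $\tilde g$ has weight zero, so it is $O(e^{-t})\tilde\omega$. For large $\tau_1$, the Bochner–Kodaira inequality therefore gives $\|Q(\rho w)\|^2\ge c\|\rho w\|^2$. Also $|d\rho|_{\tilde g}\le Ce^{-t/2}\rho$. So (1) again gives $\|\rho w\|\le C\|\rho\,\square w\|$.

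For general $w$, a partition of unity in $t$ now yields
$$\|\rho w\|\le C\big(\|\rho\,\square w\|+\|w\|_{H^1(\{|t|\le\tau_1+1\})}\big).$$
Choose smoothly bounded domains $K\Subset K'\Subset\tilde X$ with $\Gamma K=\tilde X$. Choose $\tau$ so that the sets $\gamma K$ with $|t(\gamma o)|\le\tau$ cover $\{|t|\le\tau_1+1\}$. By Rellich's theorem, for each $\varepsilon>0$ there are finitely many test forms $e_j$ with
$$\|w\|^2_{H^1(K)}\le\varepsilon\|w\|^2_{H^2(K')}+\sum_j|(w,e_j)_{L^2(g)}|^2 .$$
Apply this to $\gamma^*w$ and sum over $|t(\gamma o)|\le\tau$. By interior estimates, the squared $H^2$ norms sum to at most $C(\|\rho\,\square w\|^2+\|\rho w\|^2)$, with $C$ independent of $\varepsilon$. Taking $\varepsilon$ small proves the estimate.

The operators $P_{\xi,z},B_0,B_1$ and the Ricci form do not change when $t$ is replaced by $t+s$. Hence neither do the constants. ∎

## 4. Decaying holomorphic sections

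**Proposition 3.** *For each $x_0\in X$ there are $s\in\mathbb R$ and a smooth function $\sigma:\tilde X\to\mathbb C$ such that:*

- *$dd^c\log|\sigma|^2\ge-e^s\tilde\omega$;*
- *$\{|\sigma|\ge\varepsilon\}$ is compact for every $\varepsilon>0$;*
- *$\sigma$ does not vanish identically on $\pi^{-1}(x_0)$.*

*Proof.* Let $o$ lie over $x_0$, and normalise $t(o)=0$. For each $s$ we use the objects of Section 3 built from $t+s$. We construct $\sigma$ as a holomorphic section of $L$ for a suitable $s$.

*Step 1: peak sections.* On a small coordinate ball around $o$, write $\tilde\omega=dd^ch$ and $\tilde\eta=d^ch+dh'$. Here $d^c=\frac i2(\bar\partial-\partial)$, $h(o)=h'(o)=0$, and $h\ge c|z|^2$. Let $\kappa$ be a cutoff function in the ball, equal to 1 near $o$. Define $U_\gamma$, supported near $\gamma o$, by
$$\gamma^*U_\gamma=\kappa\, e^{\lambda(-h/2+ih')},\qquad\lambda=e^{s+t(\gamma)}.$$
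The exponential is holomorphic for the connection $d-i\lambda\tilde\eta$. Hence $\|\rho^{-1}\bar\partial_LU_\gamma\|\le C\lambda^Ce^{-c\lambda}$ for $\lambda\geq1$.

Let $I=[T,T+2m\tau+1]$ with $T$ large. For $a\in\ell^2(\{\gamma:s+t(\gamma)\in I\})$ put $U=\sum a_\gamma U_\gamma$ and $f=\bar\partial_LU$. The supports are disjoint, so
$$\|f/\rho\|\le\varepsilon(T)\|a\|_{\ell^2},$$
where $\varepsilon(T)\to0$ as $T\to\infty$, uniformly in $s$.

*Step 2: solving up to an obstruction.* By Lemma 2 and the Riesz theorem, there is a unique pair $(v',b)$ in the closure of $\{(\rho\,\square w,\Pi w)\}\subset L^2\oplus\ell^2$ such that
$$\langle w,f\rangle=\langle\rho\,\square w,v'\rangle+\langle\Pi w,b\rangle$$
for all test forms $w$. Its norm is at most $C\|f/\rho\|$. Thus $\mathcal B_s:a\mapsto b$ is a bounded linear operator.

*Step 3: some $\mathcal B_s$ has a nonzero kernel.* Suppose not. Then the polar part
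$$V_s=\lim_{\varepsilon\to0}\mathcal B_s(\mathcal B_s^*\mathcal B_s+\varepsilon)^{-1/2}\qquad\text{(strong limit)}$$
is an isometry for every $s$. Denote its matrix entries by $V_s(\gamma',j;\gamma)$. Set them equal to zero unless $s+t(\gamma)\in I$ and $|s+t(\gamma')|\le\tau$.

The entries are measurable in $s$, because $(v',b)$ can be computed by Gram–Schmidt from a fixed countable dense set of test forms. Pull-back by $\beta\in\Gamma$ carries the construction for $s$ to that for $s+t(\beta)$. By uniqueness,
$$V_s(\gamma',j;\gamma)=V_{s+t(\beta)}(\gamma'-\beta,j;\gamma-\beta).$$
The columns of an isometry have norm 1, and its rows have norm at most 1. Therefore
$$|I|=\int_{\mathbb R}\sum_{\gamma,j}|V_s(\gamma,j;0)|^2ds=\int_{\mathbb R}\sum_{\gamma,j}|V_s(0,j;-\gamma)|^2ds\le2m\tau .$$
This contradicts the choice of $I$.

*Step 4: the section.* Fix $s$ and $a\ne0$ with $\mathcal B_sa=0$, and in this step write $t$ for $t+s$. Then $v=\rho v'$ is a smooth solution of $\square v=f$, and $\|v/\rho\|\le C\|f/\rho\|$.

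Take compactly supported cutoffs $\chi_j$ exhausting $\tilde X$, with $|d\chi_j|_g\le1$. Then $|d\chi_j|_{\tilde g}\le e^{|t|/2}$. Inequality (1) with $\chi=\chi_je^{n|t|}$ gives, as $j\to\infty$,
$$\|e^{n|t|}Qv\|\le C\|f/\rho\|.$$
The form $w=\bar\partial_Lv$ satisfies $\square w=\bar\partial_Lf=0$. So (1) and dominated convergence give $\|Q(\chi_jw)\|\to0$. Hence $\bar\partial_L^*\bar\partial_Lv=0$ and $\bar\partial_L\bar\partial_L^*v=f$. Thus
$$\sigma=U-\bar\partial_L^*v$$
is a holomorphic section of $L$ with $\|e^{n|t|}\sigma\|<\infty$. Holomorphicity gives the first assertion.

A section $\sigma'$ that is holomorphic on a $g$-ball $B(x,r)$ of fixed small radius satisfies
$$|\sigma'(x)|^2\le C(1+e^{-nt(x)})\int_{B(x,r)}|\sigma'|^2dV_{\tilde g}.$$
This is the mean value inequality on the ball of radius $r\min(1,e^{-t(x)/2})$. Applied to $\sigma$, it gives the second assertion. Applied to $\bar\partial_L^*v$ near the points $\gamma o$ with $t(\gamma o)\in I$, it gives
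$$\sum|\sigma(\gamma o)-a_\gamma|^2\le C\varepsilon(T)^2\|a\|^2_{\ell^2}.$$
For $T$ large, this proves the third assertion. ∎

Only the following consequence is used later.

**Proposition 4.** *For every $A>0$ there is a smooth function $R>0$ of weight $1/2$ with*
$$R^2\ge Ae^t,\qquad R\,dd^cR\ge-\tfrac14\tilde\omega .$$

*Proof.* Use Proposition 3 and the compactness of $X$ to choose finitely many $\tilde\omega$-psh functions $u_i=e^{-s_i}\log|\sigma_i|^2\le0$ and a constant $C$ with the following property. Every point of $X$ has a lift $x$ with $t(x)\le C$ and $\max_iu_i(x)\ge-C$.

Take a smooth convex function $\beta$ that vanishes on $(-\infty,0]$ and satisfies $0\le\beta'\le1$ and $\beta(y)\ge y-1$. For large $B$, the functions $w_i=\beta(u_i+B)$ are smooth and compactly supported. They satisfy $0\le w_i\le B$ and $dd^cw_i\ge-\tilde\omega$. Put
$$R_{i\gamma}=B^{-1/2}e^{-t(\gamma)/2}\gamma^*w_i .$$
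Then $R_{i\gamma}\,dd^cR_{i\gamma}\ge-\tilde\omega$. The family is locally finite, and at most $N$ of its members are nonzero at any point, for some $N$.

Choose an even $r\geq4$ with $N^{2/r}\le4$, and put $R_0=(\sum R_{i\gamma}^r)^{1/r}$. This function is smooth and of weight $1/2$, and
$$e^{-t}R_0^2\ge e^{-C}(B-C-1)^2/B.$$
Convexity of the $\ell^r$ norm and Hölder's inequality give
$$dd^cR_0\ge\sum(R_{i\gamma}/R_0)^{r-1}dd^cR_{i\gamma}\ge-N^{2/r}\,\tilde\omega/R_0 .$$
Take $R=R_0/4$ with $B$ large. ∎

## 5. Smoothing the obstruction

From now on $\delta>0$ is small and $\ell=\log(1/\delta)$.

**Lemma 5.** *Suppose no smooth $\varphi>0$ has $D\varphi>0$. Then there is $C_1$ such that, for every small $\delta$, there is a smooth positive $(n-1,n-1)$-form $T$ on $X$ with the following properties.*

1. *The volume form $\mu=\omega\wedge T$ has mass 1, and $(C_1\ell)^{-1}\omega^n\le\mu\le C_1\delta^{-2n}\omega^n$.*
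2. *If $\varphi\ge0$ is bounded and $e^t\varphi$ is $\tilde\omega$-psh, then*
$$\int_X(\omega+D\varphi)\wedge T\le C_1\big(1+\ell^{-1}\sup\varphi\big).$$

*Proof.* Regard real $(1,1)$-forms as functions on the unit sphere bundle of $T^{1,0}X$, normalised so that $\omega\equiv1$. The convex cone $\{D\varphi:\varphi>0\}$ misses the open cone of positive continuous functions. By Hahn–Banach, there is a probability measure $\mathfrak m$ on the sphere bundle with
$$\int D\psi\,d\mathfrak m\le0\quad\text{for all smooth }\psi\ge0. \tag{2}$$

Cover $X$ by finitely many small coordinate balls $W_j$. Fix a lift of each, on which $\tilde\omega=dd^ch_j$. Choose smooth $\kappa_j\ge0$, compactly supported in $W_j$, with $\sum\kappa_j^2=1$. Let $\chi_\delta$ be a radial mollifier supported in the ball of radius $\delta$.

Given $\varphi$ as in (2) of the statement, put $a=(1+\sup\varphi)/\ell$ and $u_j=e^t\varphi+h_j$. Near $\operatorname{supp}\kappa_j$ define
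$$\varphi_j=e^{-t}(u_j*\chi_\delta-h_j)\ge0,\qquad\alpha_j=\omega+D\varphi_j=e^{-t}\big((dd^cu_j)*\chi_\delta\big)\ge0 .$$

We first compare the $\varphi_j$. For $x\in\operatorname{supp}\kappa_j$, the function $S(r)=\sup_{\bar B(x,r)}u_j$ is increasing and convex in $\log r$ up to a fixed radius. It is bounded by $C(1+\sup\varphi)$. Hence $S(K\delta)-S(\delta/K)\le C_Ka$ for each fixed $K>1$.

Let $y$ maximise $u_j$ on $\bar B(x,\delta)$. The mean value inequality on $B(y,2\delta)$, which contains $B(x,\delta)$, gives
$$0\le S(3\delta)-u_j*\chi_\delta(x)\le C\big(S(3\delta)-S(\delta)\big).$$
Consequently $\varphi_j(x)=\sup_{B_g(x,\delta)}\varphi+O(a)$. So $\varphi_i-\varphi_j=O(a)$ on $\operatorname{supp}\kappa_i\cap\operatorname{supp}\kappa_j$.

Now put
$$\psi=a\log\sum\kappa_j^2e^{\varphi_j/a}\ge0,\qquad\lambda_j=\kappa_j^2e^{(\varphi_j-\psi)/a}.$$
Then $\sum\lambda_j=1$ and $c\kappa_j^2\le\lambda_j\le C\kappa_j^2$. The forms $\kappa_j^2dd^c\log\kappa_j^2$ are bounded, so differentiation gives
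$$\psi=\sum\lambda_j\varphi_j+O(a),\qquad d\psi=\sum\lambda_jd\varphi_j+O(a),\qquad dd^c\psi\ge\sum\lambda_jdd^c\varphi_j-Ca\,\omega .$$
Therefore $\omega+D\psi\ge c\sum\kappa_j^2\alpha_j-Ca\,\omega$. By (2),
$$\int\sum\kappa_j^2\alpha_j\,d\mathfrak m\le C(1+a).$$

The functional $\beta\mapsto\int\sum\kappa_j^2e^{-t}\big((e^t\beta)*\chi_\delta\big)\,d\mathfrak m$ on $(1,1)$-currents is integration against a smooth semipositive form $T'$. This form is $O(\delta^{-2n})$, and $\int\omega\wedge T'\to1$ as $\delta\to0$. Integration by parts also gives $\int(\omega+D\varphi)\wedge\omega^{n-1}\le C(1+\sup\varphi)$. So we may take $T$ to be $T'+\ell^{-1}\omega^{n-1}$, normalised so that $\mu$ has mass 1. ∎

## 6. A Monge–Ampère equation

We use four standard facts about bounded psh functions on a ball in $\mathbb C^n$.

- **(P1)** [BT] Wedge products of the currents $dd^cu$ are continuous under bounded decreasing limits and bounded almost everywhere increasing limits. For decreasing limits, this remains true after multiplication by a continuous function of $(z,u)$. Also
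$$(dd^c\max(u,v))^n\ge1_{\{u\ge v\}}(dd^cu)^n+1_{\{u<v\}}(dd^cv)^n.$$
- **(P2)** [Ko] If $f\geq0$ and $\int f\log^{n+1}(2+f)\,dV\le C$, then $(dd^cv)^n=f\,dV$ has a continuous psh solution with zero boundary values. Its sup norm is bounded in terms of $C$ and the ball.
- **(P3)** [Ce, Ko] Let $F(z,u)\ge0$ be continuous and nondecreasing in $u$. The equation $(dd^cu)^n=F(z,u)\,dV$ has a continuous psh solution with any given continuous boundary values. This solution dominates every subsolution with boundary values no larger.
- **(P4)** [Din] If $\beta$ is a constant Kähler form and $(dd^cu)^n\ge f\beta^n$, then $dd^cu\wedge\beta^{n-1}\ge f^{1/n}\beta^n$.

Fix $q=2n+7$ and $p=q+n-1$. Let $R$ be as in Proposition 4. For a locally bounded $\tilde\omega$-psh function $\Phi\ge R^2$ of weight 1, write
$$\alpha=\tilde\omega+dd^c\Phi,\qquad H=R^{2q-2}\Phi^{-p}.$$
The function $H$ has weight $-n$, so $H\alpha^n$ is a measure on $X$.

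**Lemma 6.** *Fix $R$, and let $\mu$ be as in Lemma 5. For small $\delta$ there is such a $\Phi$ with*
$$H\alpha^n=\ell^{-n-2}\mu,\qquad \Phi\le C_R\,\ell^{1/2}e^t,$$
*where $C_R$ does not depend on $\delta$.*

*Proof.* Let $\mathcal S$ be the set of continuous $\tilde\omega$-psh functions $\Phi\ge R^2$ of weight 1 satisfying
$$\alpha^n\ge\ell^{-n-2}\,\Phi^pR^{2-2q}\mu. \tag{3}$$

*The set $\mathcal S$ is nonempty.* Take finitely many small balls $W_j'\Subset W_j$, with fixed lifts, such that the $W'_j$ cover $X$. Solve $(dd^cv_j)^n=\ell^{-n-1}\mu$ on $W_j$ with zero boundary values. Since $\mu$ has mass 1 and density $O(\delta^{-2n})$, (P2) gives $-C_2\le v_j\le0$ with $C_2$ independent of $\delta$.

Fix smooth functions $k_j$ equal to $C_2+1$ on $W'_j$ and to $-1$ near $\partial W_j$. Extend $v_j'=\max(v_j+k_j,0)$ to a function of weight 1 vanishing outside $\pi^{-1}(W_j)$. Then $dd^cv_j'\ge-C\tilde\omega$ everywhere, and $dd^cv_j'=dd^cv_j$ on $W_j'$.

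We have $\tilde\omega+dd^cR^2\ge\tilde\omega/2$. So for a small $b>0$ independent of $\delta$, the function $\Phi=R^2+b\sum v_j'$ satisfies $\alpha\ge b\,dd^cv_j$ on each $W'_j$. Hence $\alpha^n\ge b^n\ell^{-n-1}\mu$ there. As $e^{-t}\Phi$ is bounded independently of $\delta$, (3) holds for small $\delta$.

*Upper bound.* Let $\Phi\in\mathcal S$, and suppose that $M=\max e^{-t}\Phi$ is at least 1. Then $\Phi-Me^t$ has a maximum at some point $x$. Let $\beta$ be the constant form in a chart that equals $\tilde\omega$ at $x$. By (3) and Lemma 5, we have $\alpha^n\ge f\beta^n$ with $f$ continuous and $f(x)\ge c_R\,\ell^{-n-3}M^p$.

If $f(x)^{1/n}>CM$ for a suitable fixed $C$, then (P4) makes $\Phi-Me^t$ strictly subharmonic near $x$. This is impossible at a maximum. Hence $M^{p-n}\le C_R\,\ell^{n+3}$. Since $p-n=2n+6$, we get $M\le C_R\,\ell^{1/2}$.

*Perron's method.* By (P1), $\mathcal S$ is closed under maxima. Choose $\Phi_i\in\mathcal S$ increasing to $\sup\mathcal S$, and let $\Phi$ be the upper semicontinuous regularisation of the limit.

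On any small ball and its translates, replace $\Phi_i$ by the solution of equality in (3) with the same boundary values. By (P3), this gives an increasing sequence in $\mathcal S$ lying between $\Phi_i$ and $\Phi$. By (P1), $\Phi$ satisfies equality in (3) on the ball. ∎

## 7. Proof of Theorem A

The next inequality takes the place of the cohomological computation of volumes in the Kähler case. It uses exactness a second time.

**Lemma 7.** *There is $C_3$, depending only on $(X,\omega,\eta)$, with the following property. Let $A\ge C_3$, let $R$ be as in Proposition 4, and let $\Phi\ge R^2$ be a locally bounded $\tilde\omega$-psh function of weight 1. Then*
$$\int_XH\,\tilde\omega\wedge\alpha^{n-1}\le\frac{C_3}{A}\int_XH\alpha^n .$$

*Proof.* We first compute locally, assuming that $\Phi$ is smooth. For a $(1,0)$-form $x$ write $[x]=ix\wedge\bar x$. Put
$$F=R^2H=R^{2q}\Phi^{-p},\qquad x=\partial\log\Phi,\qquad y=\partial\log R,$$
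and let $b=\partial\log H=(2q-2)y-px$. We have
$$dd^c\log\Phi\le\alpha/R^2-[x],\qquad dd^c\log R\ge-\tilde\omega/(4R^2)-[y].$$
It follows that
$$dd^cF\ge F\big([2qy-px]+p[x]-2q[y]\big)-\tfrac q2H\tilde\omega-pH\alpha .$$
The real quadratic form $(2qy-px)^2+px^2-2qy^2$ has determinant
$$2pq(2q-p-1)=2pq(q-n)>0,$$
and its $x^2$ coefficient is positive. So it is positive definite, and there is $K=K(n)$ with
$$F[b]\le K\big(dd^cF+\tfrac q2H\tilde\omega+pH\alpha\big). \tag{4}$$

Choose $C_0$ with $[\eta^{1,0}]\le C_0\,\omega$, and put $\varepsilon=C_0/A$. Then $\zeta=\tilde\eta^{1,0}$ satisfies $[\zeta]\le\varepsilon R^2\tilde\omega$. By Cauchy–Schwarz,
$$\big(d(H\tilde\eta)\big)^{1,1}=H\tilde\omega+H(b\wedge\bar\zeta+\bar b\wedge\zeta)\ge\tfrac12H\tilde\omega-2\varepsilon F[b].$$
If $\varepsilon Kq\le1/4$, combining this with (4) gives
$$\tfrac14H\tilde\omega\le2\varepsilon Kp\,H\alpha+\big(d(H\tilde\eta)\big)^{1,1}+2\varepsilon K\,dd^cF. \tag{5}$$

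For general $\Phi$, local mollification gives smooth $\tilde\omega$-psh functions decreasing to $\Phi$. They are at least $R^2$, so they satisfy (5). Wedge (5) with the fixed closed positive current $S=\alpha^{n-1}$ and pass to the limit, using (P1) and bounded convergence. We obtain
$$\tfrac14H\tilde\omega\wedge S\le2\varepsilon Kp\,H\alpha^n+d(H\tilde\eta\wedge S)+2\varepsilon K\,dd^c(FS).$$
The currents $H\tilde\eta\wedge S$ and $FS$ have weight zero, so the last two terms integrate to zero over $X$. Take $C_3=8KpC_0$. ∎

*Proof of Theorem A.* Suppose there is no potential, and let $C_1$ be as in Lemma 5. Fix $A>\max(C_3,2nC_1C_3)$, then $R$ as in Proposition 4. For small $\delta$, take $T,\mu$ from Lemma 5 and $\Phi=e^t\varphi$ from Lemma 6.

Let $\alpha_{ac}$ be the absolutely continuous part of $\alpha$, and let $\lambda$ be its smallest eigenvalue with respect to $\tilde\omega$. This is a measurable function on $X$, and $\omega+D\varphi\ge\lambda\omega$. By Lemmas 5 and 6, for small $\delta$,
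$$\int_X\lambda\,d\mu\le C_1(1+C_R\,\ell^{-1/2})\le2C_1 .$$

Apply (P4) to a countable dense set of constant forms $\beta$. This shows that $H\alpha_{ac}^n\ge\ell^{-n-2}\mu$ almost everywhere. In particular $\lambda>0$ almost everywhere. Mollification and Fatou's lemma give $\tilde\omega\wedge\alpha^{n-1}\ge\tilde\omega\wedge\alpha_{ac}^{n-1}$. Therefore
$$H\,\tilde\omega\wedge\alpha^{n-1}\ge\frac{H\alpha_{ac}^n}{n\lambda}\ge\frac{\ell^{-n-2}\mu}{n\lambda}.$$
Since $\int H\alpha^n=\ell^{-n-2}$, Lemma 7 gives $\int\lambda^{-1}d\mu\le nC_3/A$. By Cauchy–Schwarz,
$$1\le\int_X\lambda\,d\mu\int_X\lambda^{-1}d\mu\le\frac{2nC_1C_3}{A}<1 .$$
This contradiction proves the theorem. ∎

## 8. Nilmanifolds

We use three theorems of Ornea and Verbitsky. Let $(X,J)$ be a compact LCK manifold with potential, with $n\ge3$. Vaisman manifolds are examples.

- **(O1)** [OV1, OV2] $X$ embeds holomorphically in a linear Hopf manifold. Conversely, submanifolds of linear Hopf manifolds have LCK metrics with potential.
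- **(O2)** [OV3] There are diffeomorphisms $\nu_i$, isotopic to the identity, such that $\nu_i^*J$ converges smoothly to a complex structure $J_\infty$ admitting a Vaisman metric.
- **(O3)** [OV3] The real parts of closed holomorphic 1-forms inject into $H^1(X,\mathbb R)$, and their image $W(J)$ is a hyperplane. On a Vaisman manifold, these forms vanish on the Lee and anti-Lee fields.

Corollary C follows from Theorem A, (O1) and (O3).

*Proof of Theorem B(1).* The Lee form $\theta$ is not exact, because a non-toral nilmanifold has no Kähler metric [BG]. On a nilmanifold, $H^*_\theta(M)=0$ for every closed non-exact real 1-form $\theta$ (Dixmier [Dix], Alaniya [Al]). Hence the LCK metric is exact.

By Theorem A, $(M,J)$ has an LCK metric with potential. By (O2), $M$ carries a Vaisman structure. Bazzoni [Ba] proved that a nilmanifold with a Vaisman structure, invariant or not, has $G\cong H_{2n-1}\times\mathbb R$. ∎

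*Proof of Theorem B(2).* By (1), $b_1(M)=2n-1$ and the centre $Z$ of $\Lambda$ is isomorphic to $\mathbb Z^2$. The manifold $M$ is a 2-torus bundle over a torus with fundamental group $\Lambda/Z\cong\mathbb Z^{2n-2}$.

We first treat $J_\infty$. The Lee and anti-Lee fields generate a locally free holomorphic isometric $\mathbb C$-action, whose closure is a compact torus $E$. For an effective torus action on a closed aspherical manifold, $\pi_1(E)$ injects into the centre of the fundamental group [CR]. So $E$ has real dimension 2 and is an elliptic curve.

By (O3) and a dimension count, $W(J_\infty)$ is the annihilator of $Z$. Integrating the closed holomorphic 1-forms therefore gives an $E$-invariant holomorphic map $a:M\to Y$ to a complex torus of dimension $n-1$. It is homotopic to the bundle projection.

Lift $a$ to a proper map from $Z\backslash G$ to the universal cover of $Y$. By homotopy invariance, each regular fibre generates $H_2(Z\backslash G,\mathbb Z)\cong\mathbb Z$. Such a fibre is a finite union of $E$-orbits, and an orbit with stabiliser $\Sigma$ has the integral class $[E]/|\Sigma|$. A generic fibre contains a free orbit. Hence $[E]$ is a generator, all stabilisers are trivial, and a generic fibre is a single orbit.

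Thus $M/E\to Y$ is a bimeromorphic morphism between aspherical manifolds, and so a homotopy equivalence. An exceptional divisor would increase $b_2$, so it is an isomorphism. In particular, a basis of the closed holomorphic 1-forms of $J_\infty$ is pointwise linearly independent.

Now return to $J$, and put $J_i=\nu_i^*J$. By (O3), the overdetermined elliptic systems $d\beta=d(J_i\beta)=0$ on real 1-forms have solution spaces of dimension $2n-2$, also for $i=\infty$. By elliptic estimates, these spaces converge smoothly to the one for $J_\infty$.

Since $W(J_i)=W(J)$, we get $W(J)=W(J_\infty)$. Pointwise independence also holds for large $i$, and hence for $J$. So $(M,J)$ has a holomorphic submersion onto a complex torus, with connected fibres of fundamental group $Z$. The fibres are elliptic curves. Their $j$-invariant is constant because the base is compact, and the monodromy is trivial because $Z$ is central. By the Fischer–Grauert theorem, the submersion is a holomorphic principal bundle.

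Choose a connection form of type $(1,0)$. Its curvature has no $(0,2)$ part. By Hodge theory on the torus, we can add a $(1,0)$-form from the base to make the curvature translation-invariant. Together with the holomorphic 1-forms of the base, this connection is a $(1,0)$-coframe with constant nilpotent structure equations. Hence $(M,J)$ is a quotient of a simply connected nilpotent Lie group with a left-invariant complex structure. Malcev rigidity identifies this group and its lattice with $(G,\Lambda)$. ∎
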